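\documentclass[12pt,leqno]{amsart}\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Sy}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Rel}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}

\title{A torsion-free simple group of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69, 20E32, 20F65}
\keywords{Intermediate growth, simple group, torsion-free group,
alternating group, wreath product, right-angled Artin group}

\begin{document}

\begin{abstract}
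It is shown that there exists a finitely generated simple group
which is torsion-free and of intermediate growth.
The group is the commutator subgroup of a limit of subgroups
of finite extensions of right-angled Artin groups.
Simplicity comes from alternating groups generated by overlapping cycles,
and torsion is excluded by means of cycle products in wreath products.
Growth is reduced in two steps. The first one allows torsion,
and the second one removes it at an arbitrarily small cost in entropy.
\end{abstract}

\maketitle

\begin{flushright}
\emph{H\^atez-vous lentement, et, sans perdre courage,}\\
\emph{Vingt fois sur le m\'etier remettez votre ouvrage.}\\
(Boileau, in \emph{L'Art po\'etique}.)
\end{flushright}

\section{\textbf{Growth, simplicity and torsion}}
\label{intro}

Let $G$ be a group given with a finite generating set,
and let $B_G(n)$ be its ball of radius $n$.
The \textbf{entropy} of $G$ is
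$$
\lim_{n\to\infty}\frac{\log |B_G(n)|}{n} \,=\, \inf_{n\ge1}\frac{\log |B_G(n)|}{n}.
$$
The group has \textbf{intermediate growth} if its entropy is zero
and $|B_G(n)|$ is not bounded by a polynomial.

The first groups of intermediate growth are due to Grigorchuk \cite{Grig84}.
Torsion-free examples followed soon after \cite{Grig85}, see also \cite{BaEr12};
they are far from being simple.
Simple examples were found much later by Nekrashevych \cite{Nekr18},
see also \cite{BaNZ22}, \cite{Zhan26}.
They are alternating full groups, and are generated by elements of order three.
Torsion is equally present in the simple amenable groups
of \cite{JuMo13} and \cite{KiSc23}.
To our knowledge, it has remained open whether a group of intermediate growth
can be both simple and torsion-free.
Our purpose is to settle this question.

\begin{thm}
\label{main}
There exists a finitely generated, torsion-free, simple group of intermediate growth.
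\end{thm}

Lemmas \ref{alt} and \ref{cycleproduct} involve two classical devices by which Bacher and de la Harpe \cite{BaHa18}
compute conjugacy growth series.
One is to describe a permutation group by a graph
which records how generating cycles overlap.
The other is to describe an element of a wreath product $H\wr\Sy(X)$
by the products of its coordinates along cycles.
Here the first device produces simple quotients,
and the second one detects elements of infinite order.

\vskip.2cm

Let $\Delta$ be a finite simple graph. Its vertices are called \textbf{colours}, and form a set $V$.
The \textbf{right-angled Artin group} $A$ of $\Delta$ has generators $a_v$, for $v\in V$,
which commute when their colours are adjacent.
It is torsion-free \cite{Char07}.
For $U\subset V$, let $A_U=\langle a_v : v\in U\rangle$,
and let $\rho_U : A\to A_U$ be the retraction which kills the other generators.
We write $\lk v$ for the set of neighbours of $v$, and $\st v=\lk v\cup\{v\}$.
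For a clique $\kappa$, set $a_\kappa=\prod_{v\in\kappa}a_v$.
A finite group $P$ acting on $\Delta$ gives rise to a group
$W=A\rtimes P$, with $pa_vp^{-1}=a_{pv}$.
The elements $a_v^{\pm1}$ and $p\in P$ are the \textbf{letters} of $W$.

Let $F$ be the free group on $s_1,\dots,s_r,c$.
Balls in quotients of $F$ refer to these generators.

\begin{defn}
A \textbf{model} consists of $\Delta$ and $P$ as above, a non-empty clique $\kappa$,
and a homomorphism $\theta : F\to W$.
We set $V_*=P\kappa$ and $\Gamma=\theta(F)$, and require the following.
\begin{itemize}
\item[(Gen)]
$F$ maps onto $P$. Each $\theta(s_i)$ lies in $A_{V\smallsetminus V_*}\rtimes P$.
We have $\theta(c)=a_\kappa b p_c$, where $p_c\in P$ preserves $\kappa$,
and $b$ is a word in colours which are outside $V_*$ and adjacent to all of $\kappa$.
\item[(Fai)]
$P$ acts faithfully on the set of translates of $\kappa$.
\item[(Irr)]
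$V_*\not\subset\st v\cup\st v'$ for all $v,v'\in V$.
\end{itemize}
The model is \textbf{torsion-free} if, moreover,
\begin{itemize}
\item[(TF)]
the image of $F$ in $W/[A,A]=\Z^V\rtimes P$ is torsion-free.
\end{itemize}
In this case $\Gamma$ is torsion-free.
A model \textbf{satisfies} a set $\Rel\subset F$ if $\Rel\subset\ker\theta$.
\end{defn}

The theorem rests on three propositions, which are proved in later sections.

\begin{prop}
\label{start}
For some $r$, there is a finite set $\Rel_0\subset F$, satisfied by a torsion-free model,
such that the commutator subgroup of $F/\langle\!\langle\Rel_0\rangle\!\rangle$
is finitely generated and perfect.
\end{prop}

\begin{prop}
\label{simple}
Let $\Rel\supset\Rel_0$ be a finite set satisfied by a torsion-free model,
and let $g\in[F,F]$.
Then $\Rel$ is satisfied by a torsion-free model in which either $\theta(g)=1$,
or $\theta(g)$ normally generates the group $[\Gamma,\Gamma]$.
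\end{prop}

\begin{prop}
\label{growth}
Let $\Rel$ be a finite set satisfied by a torsion-free model, and let $\varepsilon>0$.
Then $\Rel$ is satisfied by a torsion-free model in which
$|B_\Gamma(n)|\le\exp(\varepsilon n)$ for some $n\ge1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate $[F,F]$ as $g_1,g_2,\dots$.
We construct finite sets $\Rel_0\subset\Rel_1\subset\cdots$,
with $\Rel_i$ satisfied by a torsion-free model $\theta_i$.

Apply Proposition \ref{simple} to $\Rel_{i-1}$ and $g_i$.
Adjoin either the relation $g_i$, or finitely many relations which express
the generators of the commutator subgroup as products of $[F,F]$-conjugates of $g_i^{\pm1}$.
Then apply Proposition \ref{growth} with $\varepsilon=1/i$,
and adjoin all relations of length at most $2n$ of the resulting model.
This defines $\Rel_i$.

Along a subsequence, the truth of $\theta_i(g)=1$ is eventually constant for each $g\in F$.
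This defines a quotient $\Gamma_\infty$ of $F$, in which all the $\Rel_i$ hold.
Its entropy is zero.
It is torsion-free and non-abelian, since all the groups $\theta_i(F)$ are so
(for the second property, see Lemma \ref{alt}).
Hence $G=[\Gamma_\infty,\Gamma_\infty]$ is infinite, finitely generated,
torsion-free, simple, and of zero entropy.
It is not virtually nilpotent, so that its growth is not polynomial \cite{Grom81}.
\end{proof}

\begin{rem}
Several tools are borrowed.
Limits of marked groups go back to \cite{Grig84}.
Right-angled Artin groups generated by hyperplanes appear in \cite{HaWi08},
and alternating quotients obtained by gluing finite actions in \cite{Wilt12}.
Our treatment of torsion adapts that of Linnell--Schick \cite{LiSc07} and Schreve \cite{Schr14};
the additional difficulty is to avoid unwanted simple quotients.
The mirrors of Section \ref{sectiongrowth} are a form of the reflection argument of \cite{Nekr18},
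and the counting of traverses comes from \cite{BaNZ22}.
Estimating the growth of a wreath product by the number of points
which visit a fixed set is the method of \cite{BaEr12}.
We obtain no explicit upper bound for the growth function in Theorem \ref{main}.
\end{rem}

\subsection*{Overview}
Section \ref{sectionwalls} explains how to pass from models to wreath products and back,
and contains the proof of Proposition \ref{start}.
In Section \ref{sectionnet}, we attach permutation actions to graphs.
Propositions \ref{simple} and \ref{growth} are proved
in Sections \ref{sectionsimple} and \ref{sectiongrowth}.
Elementary facts are collected in Appendix \ref{AppA},
and the cohomology we need in Appendix \ref{AppB}.

\section{\textbf{Walls, wreath products, and proof of Proposition \ref{start}}}
\label{sectionwalls}

\subsection{Counting walls}
Fix a model. We use the same symbol for an element of $F$ and its image in $\Gamma$.
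Let $\Xi$ be the universal cover of the Salvetti complex of $A$.
It is a finite-dimensional CAT(0) cube complex \cite{Char07} with vertex set $A=W/P$,
on which $W$ acts cocompactly with finite stabilizers.
The oriented edge from $wP$ to $wa_vP$ is denoted by $(w,v)$; thus $(wp,v)=(w,pv)$.

The \textbf{hyperplane} of $(w,v)$ is the set of edges $(wb,v)$ with $b\in A_{\lk v}$.
For $v\in V_*$, its \textbf{bundle} is the set of edges $(wb,v)$ with $b\in A_{\st v}$.
Hyperplanes and bundles are called \textbf{walls}, and form a $W$-set $\K$.
The stabilizer of a wall through $(w,v)$ is contained in $wA_{\st v}Pw^{-1}$.

For $w\in W$, let $\cro(w)\in\Z^{(\K)}$ count, with signs,
the walls crossed by an edge path from $P$ to $wP$.
It does not depend on the path, and $\cro(ww')=\cro(w)+w\cro(w')$.
Let $\tilde\kappa$ be the set of bundles of the edges $(1,v)$, for $v\in\kappa$.
By (Gen), the element $c$ preserves $\tilde\kappa$.
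On bundles, $\cro(c)$ is the characteristic function of $\tilde\kappa$, and $\cro(s_i)$ vanishes.

For a subgroup $K$ of $W$, summation over orbits gives a homomorphism
$$
\cro_K : K\longrightarrow\Z^{(K\backslash\K)} .
$$
Let $K^\sharp$ be its kernel, and $K^{\sharp m}$ the kernel of its reduction modulo $m$.
Only hyperplanes matter here, since bundles are unions of hyperplanes.
Both operations preserve inclusions, and $A^\sharp=[A,A]$.
If $K$ is normal in a subgroup $\Lambda$ of $W$, so are $K^\sharp$ and $K^{\sharp m}$,
and $\cro$ induces an embedding
$$
\Lambda/K^\sharp\hookrightarrow\Z^{(K\backslash\K)}\rtimes\Lambda/K .
$$
If $K$ has finite index in $W$, then $K/K^\sharp$ is free abelian of finite rank,
and the subgroups $K^{\sharp m}/K^\sharp$ define its profinite topology.
In this topology every subgroup is closed, and inherits its own profinite topology.

\begin{obs}
\label{push}
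Let $K,R$ be subgroups of $W$ and $\beta : K\to R$ a homomorphism.
Suppose that a $\beta$-equivariant self-map of the $1$-skeleton of $\Xi$
sends vertices to vertices, and oriented edges to oriented edges or vertices.
Suppose that two opposite edges of a square are either both collapsed
or sent into a common hyperplane.
Then crossing numbers can be pushed forward, so that
$\beta(K^\sharp)\subset R^\sharp$ and $\beta(K^{\sharp m})\subset R^{\sharp m}$.
\end{obs}

A subgroup $R$ of finite index in $A$ is \textbf{stable}
if it is normal in $W$ and $\rho_U(R)\subset R$ for all $U\subset V$.
If $R_0\subset A$ is normal of finite index in $W$, then $\bigcap_U\rho_U^{-1}(R_0)$ is stable.
Hence every subgroup of finite index of $W$ contains a stable subgroup.

\begin{lem}
\label{stable}
Let $R$ be stable.
\begin{enumerate}
\item[(i)] $R^{\sharp m}$ is stable.
\item[(ii)] $A/R^\sharp$ is torsion-free.
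\item[(iii)] If $\gamma\in\Gamma$ preserves the image in $R\backslash\K$
of every $\Gamma$-translate of $\tilde\kappa$, then $\gamma\in R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply Observation \ref{push} to the retractions $\rho_U$.

(ii) Otherwise, there are $b\in A\smallsetminus R$ and a prime $e$ with $b^e\in R^\sharp$.
Choose $U$ minimal such that $\rho_U(b)\notin R$.
By Observation \ref{push}, we may replace $b$ by $\rho_U(b)$.
Choose $v\in U$ and set $\rho=\rho_{V\smallsetminus\{v\}}$, so that $\rho(b)\in R$.

The hyperplanes of colour $v$ are dual to a tree $\mathcal T_v$,
whose vertex stabilizers in $A$ are the conjugates of $A_{V\smallsetminus\{v\}}$.
Suppose that $b$ fixes a vertex of $R\backslash\mathcal T_v$.
Then $b\in Rgyg^{-1}$ with $g\in A$ and $y\in A_{V\smallsetminus\{v\}}$.
Applying $\rho$ gives $y\in R$, hence $b\in R$, which is absurd.
Thus $b$ acts on $R\backslash\mathcal T_v$ with order $e$ and without fixed vertex.
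By Lemma \ref{cycleproduct}, $\cro_R(b^e)\ne0$, a contradiction.

(iii) By (Gen) and (Fai), we have $\gamma\in A$.
The bundles in a translate of $\tilde\kappa$ have distinct colours,
so that $\gamma$ fixes each of them modulo $R$.
Hence, for each $v\in V_*$, the image of $\gamma$ in $A/R$
is conjugate into that of $A_{\st v}$, and is therefore conjugate to the image of $\rho_{\st v}(\gamma)$.
The retractions induce endomorphisms of $A/R$.
Composing them, we find that $\gamma$ is conjugate modulo $R$ to $\rho_U(\gamma)$,
where $U=\bigcap_{v\in V_*}\st v$.
By (Irr), $U$ is empty.
\end{proof}

\subsection{From wreath products to models}
A \textbf{lamp system} consists of a group $C$ with a free abelian normal subgroup $M$ of finite index,
a $C$-set $\W$, a non-empty finite subset $\kappa\subset\W$, and a homomorphism
$$
\psi : F\longrightarrow\Z^{(\W)}\rtimes C,\qquad \psi(g)=(f(g),\bar g),
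$$
such that $F$ maps onto $C$ and the following holds.
\begin{itemize}
\item[(L1)]
$\bar c$ preserves $\kappa$. On $C\kappa$, the function $f(c)$
is the characteristic function of $\kappa$, and the $f(s_i)$ vanish.
\item[(L2)]
There is an orbit $\W_0\subset C\kappa$ such that, for all $x\in\W$ and $y\in\W_0$,
the sum $M_x+M_y$ of the stabilizers has infinite index in $M$.
\end{itemize}
We always discard the orbits on which all $f(g)$ vanish. Finitely many orbits remain.

\begin{lem}
\label{realize}
Consider a lamp system and a finite set $\Rel\subset\ker\psi$.
There is $m_0$ with the following property.
Let $M'\subset m_0M$ be normal of finite index in $C$, and set $P=C/M'$ and $V=M'\backslash\W$.
Then there are a $P$-invariant graph on $V$ and a homomorphism $\theta : F\to A\rtimes P$
which kills $\Rel$, satisfies \emph{(Gen)} and \emph{(Irr)} for the image of $\kappa$,
and induces in $\Z^V\rtimes P$ the reduction of $\psi$.
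\end{lem}

\begin{proof}
Let $E\subset\W$ be a finite set which contains the supports of $f(c)$ and of the $f(s_i)$,
as well as those of $\bar x_1\cdots\bar x_{t-1}f(x_t)$
for all words $x_1\cdots x_n$ in $\Rel$ and all $t\le n$.
Join the images in $V$ of $gx$ and $gx'$, if they are distinct, for all $x,x'\in E$ and $g\in C$.
For a generator $s$ of $F$, set $\theta(s)=\big(\prod_x a_{M'x}^{f(s)(x)}\big)\bar s$.

A word of $\Rel$ maps to a product of commuting generators with zero exponent sums, hence to $1$.
Choose $m_0$ such that the points of $\kappa$ are distinct modulo $m_0M$.
Then (Gen) follows from (L1).

The star of $M'x$ is the image of at most $d=|E|^2[C:M]$ orbits of $M_x$.
For $y\in\W_0$, the image of $M_xy$ fills a proportion
$$
[M:M_x+M_y+M']^{-1}\le 1/m_0
$$
of the image of $My$, by (L2).
If we also take $m_0>2d$, two stars cannot cover the image of $\W_0$.
\end{proof}

\subsection{Proof of Proposition \ref{start}}
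Let $M$ be the lattice of vectors of sum zero in $\Z^5$.
The group $C=M\rtimes\Alt(5)$ is perfect; let $x_1,\dots,x_r$ generate it.
Set $\W=C\times\{0,\dots,r\}$ and $\kappa=\{(1,0)\}$, and define
$$
\psi(s_i)=(\delta_{(1,i)},x_i),\qquad \psi(c)=(\delta_{(1,0)},1).
$$
This is a lamp system.
Set $G=\psi(F)$ and $G^0=[G,G]$, and let $N$ be the abelian kernel of $G\to C$, so that $G=G^0N$.

Write the generators of $G$ as $h_in_i$, with $h_i\in G^0$ and $n_i\in N$.
The $h_i$ and the $[n_i,h_j]$ generate a normal subgroup with abelian quotient,
and therefore generate $G^0$.
The group $G/[G^0,G^0]$ is a product of two abelian normal subgroups, hence is nilpotent.
The image of $N$ generates it modulo commutators, and so is the whole group.
Thus $G^0$ is perfect.

Finitely many relations $\Rel_0$ of $G$ express that our generators of $G^0$
generate a perfect normal subgroup with abelian quotient.
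Apply Lemma \ref{realize} to $\Rel_0$.
Condition (Fai) is clear.
The colours are the edges of the Cayley graph of $P$ with respect to $s_1,\dots,s_r,c$.
As $P$ acts freely on this graph, (TF) follows from Lemma \ref{cycleproduct}.
\hfill$\square$

\section{\textbf{Some permutation groups defined by graphs}}
\label{sectionnet}

Fix a model, not necessarily torsion-free.
The permutations constructed below act on the right.

Two colours are \textbf{remote} if they are distinct and not adjacent. Fix $o\in V_*$.
By (Irr), we can choose for each $p\in P$ a sequence
$o=o_0,o_1,\dots,o_n=po$ in $V_*$, with consecutive terms remote,
such that each colour of $V_*$ occurs at least $|P|$ times among $o_1,\dots,o_{n-1}$.
Fix also distinct primes $\ell_0,\ell_1,\dots$ and $\ell'_1,\ell'_2,\dots$, all larger than $2|P|+5$.
Only finitely many of them will be used.

A \textbf{network} is a connected graph $Z$ with degrees at most $2|P|+5$,
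in which loops and multiple edges are allowed.
Its edges have length one, are oriented, and are labelled by elements of $P$;
the label is $1$ unless otherwise stated.
Some edges labelled $1$ may be declared \textbf{special}.
The half-edges at each vertex are numbered by distinct elements of $\Z/\ell_0$.
A connected covering of a network is again a network.

Subdivide each edge according to the sequence chosen for its label.
The vertices of the subdivision are the \textbf{junctions}.
A junction $j$ has a colour $o(j)$ and a prime $\ell(j)$.
For a vertex of $Z$, these are $o$ and $\ell_0$.
For the $i$th interior point of an edge, they are $o_i$ and $\ell_i$,
with $\ell'_i$ instead of $\ell_i$ on a special edge;
the two half-edges at such a point are numbered $0$ and $1$.
For a small edge from $j$ to $k$, set $t_{jk}=p$ if it is the last piece of an edge labelled $p$,
and $t_{jk}=1$ otherwise.
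Then $o(j)$ and $t_{jk}o(k)$ are remote.

Let $X(Z)$ be the set of triples $(j,i,y)$, with $j$ a junction, $i\in\Z/\ell(j)$ and $y\in P$,
subject to the identifications
$$
(j,i,t_{jk}y)=(k,i',y)
$$
whenever a small edge from $j$ to $k$ has the numbers $i$ at $j$ and $i'$ at $k$.
Its elements are called \textbf{particles}.
The group $P$ acts freely by right multiplication on $y$, and its orbits are the \textbf{sheets}.
A sheet lies either on two junctions, or on one only, in which case it is \textbf{free}.
Every junction has a free sheet.

The colour $y^{-1}o(j)$ is \textbf{active} at the particle $(j,i,y)$.
A particle has either one active colour or two remote ones. Set
$$
(j,i,y)\,a_v=(j,i+1,y)\qquad\text{if } yv=o(j),
$$
and let $a_v$ fix the particles at which $v$ is not active.
Adjacent colours have disjoint supports, and $pa_vp^{-1}$ acts as $a_{pv}$.
We have thus defined an action of $W$ on $X(Z)$, in which the colours outside $V_*$ act trivially.

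We place a free sheet at its junction, and any other sheet at the middle of its small edge.
Under a word in the letters of $W$, a particle then traces a path in $Z$.
Distances between particles are measured in $Z$.
A covering of networks induces an equivariant map, along which these paths lift.
Over a subtree of $Z$, the $t_{jk}$ can be absorbed into the coordinates $y$.
This gives a \textbf{common coordinate} $u\in P$,
which is preserved by the $a_v$ and multiplied on the right by $P$.

\begin{lem}
\label{basic}
Let $Z$ be a network.
\begin{enumerate}
\item[(i)] We have $c=c_1c_2$, where $c_1,c_2$ are powers of $c$
which act on $P\sqcup X(Z)$ as $a_\kappa$ and $p_c$.
The group $\Gamma_2=\langle s_1,\dots,s_r,c_2\rangle$ acts through its projection onto $P$.
A given particle can be advanced round a given junction on which it lies
by some $\Gamma_2$-conjugate of $c_1$.
\item[(ii)] Under a word in $A_{\st v}$, a particle stays at distance less than $2$ from its starting point.
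In particular, stabilizers of walls have finite orbits.
\item[(iii)] Let $\tilde Z\to Z$ be a connected infinite cyclic covering,
and let $K\subset W$ be a subgroup acting trivially on $X(Z)$.
Then $K$ translates each fibre of $X(\tilde Z)\to X(Z)$, and $K^\sharp$ acts trivially on $X(\tilde Z)$.
All $\Gamma$-orbits in $X(\tilde Z)$ are infinite.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The element $c$ acts as the product of $a_\kappa$ and $p_c$,
which commute and have coprime finite orders.
Every active colour lies in a translate of $\kappa$,
and a clique contains at most one of the active colours of a particle.

(ii) Along the interior of an edge of $Z$, a particle keeps its common coordinate $u$.
It can use a junction $j$ only if $o(j)\in\st(uv)$, and some junction of the edge fails this test, by (Irr).
Hence the particle never runs through a whole edge.

(iii) Choose an integral cochain defining the covering, and a particle $x\in X(Z)$.
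The translation of the fibre of $x$ by $k\in K$ is a sum over the edges $(w,v)$ of a path from $P$ to $kP$.
Each term is the value of the cochain on the path traced by $xw$ under $a_v$.
It is $K$-invariant. It is also the same for opposite edges of a square,
since adjacent colours have disjoint supports.
Hence the sum depends only on $\cro_K(k)$. The last claim follows from (i).
\end{proof}

A \textbf{flower} is a wedge of $|P|$ cycles of length $5$, with labels $(p,1,1,1,1)$ for $p\in P$.
The next lemma plays the part of the criterion of \cite{BaHa18} on connected transposition graphs.

\begin{lem}
\label{alt}
Let $Z$ be a finite network which contains a flower and exactly one special edge.
Then the image of $\Gamma$ in $\Sy(X(Z))$ contains $\Alt(X(Z))$.
\end{lem}

\begin{proof}
By Lemma \ref{basic}(i), this image contains $P$ and the $a_{q\kappa}$, for $q\in P$.
It also contains the power $\alpha(\ell,q)$ of $a_{q\kappa}$ which retains only the cycles of length $\ell$.

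\emph{First step: a $3$-cycle.}
Let $j_1,\dots,j_n$ be the interior junctions of the special edge, and $u$ the common coordinate.
Choose $q_i\in P$ with $o(j_i)\in q_i\kappa$, in such a way that every pair
formed by a translate of $\kappa$ and one of its elements occurs as some $(q_i\kappa,o(j_i))$.
The permutation $\alpha_i=\alpha(\ell'_i,q_i)$ has one cycle, round $j_i$,
for each $u$ such that $o(j_i)\in uq_i\kappa$.
Let $E_i$ be the set of those $u$ which satisfy this condition for the indices $1,\dots,i$.
By (Fai), $E_n=\{1\}$.

We construct elements $\tau_i$ having one cycle for each coordinate $u\in E_i$, and no other.
These cycles all run through the same sequence of sheets, which lie on $j_1,\dots,j_i$.
For $i<n$, exactly one of these sheets lies on $j_{i+1}$.
Start with $\tau_1=\alpha_1$.
By Lemma \ref{cycles}(i), the commutator $[\tau_i,\alpha_{i+1}]$ has one $3$-cycle for each $u\in E_{i+1}$,
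with two points on $j_{i+1}$ and one point off it.
If $i+1<n$, conjugate it by a power of $\alpha_{i+1}$
which brings one of the two points to the sheet shared with $j_{i+2}$.
This gives $\tau_{i+1}$. In the end, $\tau_n$ is a $3$-cycle.

\emph{Second step: connectedness.}
Join two particles if they are moved by a common $3$-cycle of the image of $\Gamma$.
The components of this graph are permuted by $\Gamma$.
Say that a junction $j$ is good if, for each $y$, the particles $(j,i,y)$ lie in one component.
Thanks to the action of $P$, it is enough to check this for one $y$.

Some component contains a particle $z$ on $j_n$ and a particle off $j_n$.
A suitable $\alpha(\ell'_n,q)$ moves $z$ round $j_n$ and fixes the other particle.
It preserves the component, so that $j_n$ is good.
Let now $j$ be good and $k$ adjacent to $j$.
Some component contains a particle of the shared sheet and a particle of a free sheet of $j$.
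As $\ell(k)\ne\ell(j)$, the same argument shows that $k$ is good.

Thus all junctions are good, and components are $A$-invariant.
The group $A$ is transitive, since it can bring any particle to the centre of the flower,
and change its coordinate arbitrarily by going round the cycles.
We conclude by Lemma \ref{cycles}(ii).
\end{proof}

\section{\textbf{Proof of Proposition \ref{simple}}}
\label{sectionsimple}

Fix a torsion-free model satisfying $\Rel$.
The group $\Gamma^0=[\Gamma,\Gamma]$ is finitely generated and perfect.
We construct a torsion-free model satisfying $\Rel$, with groups $\Gamma'$ and $P'$, such that
\begin{enumerate}
\item[(a)] $g$ is either trivial in $\Gamma'$ or non-trivial in $P'$;
\item[(b)] if $g$ is non-trivial in $P$, it normally generates $[\Gamma',\Gamma']$.
\end{enumerate}
At most two applications of this construction prove the proposition.

By (TF) and Lemma \ref{overgroup}, $\Gamma$ lies in a torsion-free subgroup $\Lambda$ of finite index in $W$.
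This subgroup acts freely on $\Xi$.
Let $Z$ consist of two flowers joined by a path of length at least $10$, with exactly one special edge.
Set $X=X(Z)$. By Lemma \ref{alt}, $\Gamma^0$ acts as $\Alt(X)$.
If $g$ is non-trivial in $P$ and the path is long enough,
$g$ changes the common coordinate of the particles in its middle.
We may therefore assume in this case that $g$ acts non-trivially on $X$.

\subsection{Local labels}
Let $\omega$ be a sheet. The ball of radius $2$ around it is a tree; let $u$ be a common coordinate on it.
For $z\in X$, set $\beta_\omega(z,p)=1$ and
$$
\beta_\omega(z,a_v)=
\begin{cases}
a_{u(z)v}&\text{if the orbit } zA_{\lk v}\text{ meets }\omega,\\
1&\text{otherwise.}
\end{cases}
$$
This makes sense by Lemma \ref{basic}(ii). We have $\beta_\omega(zp,a_v)=\beta_\omega(z,a_{pv})$.
For adjacent $v,v'$, we have $\beta_\omega(za_{v'},a_v)=\beta_\omega(z,a_v)$,
and this element commutes with $\beta_\omega(z,a_{v'})$.
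Hence $\beta_\omega$ extends to a cocycle $X\times W\to A$:
$$
\beta_\omega(z,ww')=\beta_\omega(z,w)\,\beta_\omega(zw,w').
$$
We call it the \textbf{label} at $\omega$.
It is trivial along paths which stay at distance at least $2$ from $\omega$.

Let $K_0$ be the kernel of the action of $\Lambda$ on $X$.
For $R$ stable, let $L(R)$ be the group of $k\in K_0$ such that $\beta_\omega(z,k)\in R$ for all $\omega$ and $z$.
A subgroup is \textbf{admissible} if it is obtained from $K_0$ by finitely many operations
$$
K\longmapsto K\cap L(R)\qquad\text{and}\qquad K\longmapsto K^{\sharp m}.
$$
Admissible subgroups are normal of finite index in $\Lambda$.
Since the operations preserve inclusions, any two admissible subgroups contain a third one.

\begin{lem}
\label{kill}
For $K$ admissible and $e$ prime, there is an admissible $K'\subset K$
such that the restriction $H^n(K;\mathbf F_e)\to H^n(K';\mathbf F_e)$ is zero for all $n\ge1$.
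\end{lem}

\begin{proof}
Fix $x\in X$, and call an edge $(w,v)$ active if $v$ is active at $xw$.
Since adjacent colours have disjoint supports,
the active edges form a $K$-invariant family of hyperplanes, no two of which cross.
Let $\mathcal T$ be the dual tree; the quotient $K\backslash\mathcal T$ is finite.

The vertex of $\mathcal T$ containing $wP$ is the coset $wA_UP$,
where $U$ is the set of colours not active at $z=xw$.
As $A_U$ fixes $z$ and $P$ acts freely on $X$, its stabilizer in $K$ is $K\cap wA_Uw^{-1}$.
Similarly, edge stabilizers are of the form $K\cap wA_{\lk v}w^{-1}$, with $\lk v\subset U$.
If $\omega$ is the sheet of $z$, then $\beta_\omega(z,b)=u(z)\,b\,u(z)^{-1}$ for $b\in A_U$. Hence
$$
L(R)\cap wA_Uw^{-1}\subset R .
$$
The groups $wA_Uw^{-1}$ and $wA_{\lk v}w^{-1}$ are retracts of $A$.
By intersecting with $L(R)$, we can therefore push the stabilizers
of finitely many vertices and edges into any prescribed subgroups of finite index.
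By (Good) of Appendix \ref{AppB}, this allows us to kill the cohomology of all stabilizers in positive degrees.

There are finitely many classes $\xi\in H^n(K;\mathbf F_e)$, $n\ge1$, to consider.
After a first such operation, $\xi$ vanishes on all vertex stabilizers.
If $n\ge2$, it then comes from the cohomology of degree $n-1$ of the edge stabilizers, by (MV),
and a second operation kills it.
If $n=1$, it comes from the quotient graph,
so that it is a combination of crossing numbers modulo $e$.
The operation $K\mapsto K^{\sharp e}$ kills it.
\end{proof}

\begin{lem}
\label{notorsion}
Every admissible subgroup contains an admissible subgroup $K$ such that $\Lambda/K^\sharp$ is torsion-free.
\end{lem}

\begin{proof}
Apply Lemmas \ref{kill} and \ref{smith} to each prime dividing $[\Lambda:K_0]$.
We obtain an admissible $K_1$, inside the given subgroup,
such that $w\in\Lambda$ and $w^e\in K_1$, with $e$ prime, imply $w\in K_0$.
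Let $R$ be a stable subgroup contained in all those used to define $K_1$, and set $K=K_1\cap L(R)$.

Suppose that $w^e\in K^\sharp$. Then $w\in K_0$.
Observation \ref{push}, applied to the map $w'P\mapsto\beta_\omega(z,w')$,
gives $\beta_\omega(z,K^\sharp)\subset R^\sharp$.
Thus $\beta_\omega(z,w)^e\in R^\sharp$, and Lemma \ref{stable}(ii) shows that $w\in L(R)$.

Follow now the sequence of operations which defines $K$.
The element $w$ survives each intersection with a group $L(\cdot)$.
If $w$ lies in a term $H$ of the sequence, then $w^e\in K^\sharp\subset H^\sharp$,
hence $w\in H^\sharp\subset H^{\sharp m}$.
It follows that $w\in K$, and finally that $w\in K^\sharp$.
\end{proof}

\subsection{Two consequences of locality}

\begin{lem}
\label{maximal}
Let $K$ be admissible.
The only maximal normal subgroup of $\Gamma^0$ which contains $\Gamma^0\cap(K^\sharp)^\sharp$
is $N=\Gamma^0\cap K_0$.
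\end{lem}

\begin{proof}
\emph{First step.}
For a sheet $\omega$, let $D_\omega$ be the set of $\gamma\in\Gamma$
such that $z\gamma=z$ and $\beta_\omega(z,\gamma)=1$ for some particle $z$.
It is invariant under inversion and conjugation. We claim that it generates $\Gamma$.

One of the flowers is at distance at least $5$ from $\omega$.
At its particles, the $s_i$ and the powers of $c$ have trivial labels.
We use the notation of Lemma \ref{basic}(i).
The element $c_1$ fixes some of these particles, for example a particle $(j,i,1)$
of a free sheet with $o(j)\notin\kappa$. Hence $c_1\in D_\omega$.
The kernel of $\Gamma_2\to P$ is also contained in $D_\omega$.
Thus $\Gamma/\langle D_\omega\rangle$ is a quotient of $P$.

Let $z$ be a particle at the centre of the flower, and $p\in P$.
A product of $\Gamma_2$-conjugates of $c_1$ takes $z$ to $zp$ by going round a cycle of the flower.
Multiplying it by an element of $\Gamma_2$ above $p^{-1}$ gives an element of $D_\omega$.
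Hence $p$ is trivial in the quotient, and the claim follows.

\emph{Second step.}
Let $H\ne N$ be a maximal normal subgroup as in the statement.
The simple group $Q=\Gamma^0/H$ is not abelian, and $N$ maps onto it.
Let $R$ be stable and contained in all the stable subgroups used to define $K$.
The image of $L(R)$ in $\Lambda/(K^\sharp)^\sharp$ is solvable, so that $N\cap L(R)\subset H$.

Now $N\cap L(R)$ is the intersection of the kernels of the homomorphisms
$\beta_\omega(z,\cdot) : N\to A/R$, which are finite in number.
If all these kernels mapped onto $Q$, so would their iterated commutator, and hence their intersection.
Therefore one of them, given by a pair $(\omega,z)$, is contained in $H$.

If $\gamma\in\Gamma$ fixes $z$ and $\beta_\omega(z,\gamma)=1$, then $[\gamma,N]$ lies in this kernel, hence in $H$.
Since $\Gamma^0$ is transitive on $X$ and normalizes $H$, we have $[\gamma,N]\subset H$ for all $\gamma\in D_\omega$.
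This property passes to products.
By the first step $[N,N]\subset H$, which is absurd.
\end{proof}

\begin{lem}
\label{faithful}
Let $K$ be admissible. Then $\tilde\kappa$ maps injectively to $K\backslash\K$.
If $\gamma\in\Gamma$ preserves the image in $K\backslash\K$
of every $\Gamma$-translate of $\tilde\kappa$, then $\gamma\in K$.
\end{lem}

\begin{proof}
An element which sends the bundle of $(1,v')$ to that of $(1,v)$
has the form $bp$, with $b\in A_{\st v}$ and $pv'=v$.
It multiplies local common coordinates by $p$, so that it lies in $K_0$ only if $p=1$.
This proves the first claim.

The elements $\gamma$ of the second claim form a normal subgroup $J$ of $\Gamma$.
Each of them can be written $\gamma=k\sigma$, with $k\in K$ and $\sigma\in A_{\st v}P$ for some $v$.
It moves particles by less than $2$.
The image of $J$ in $\Sy(X)$ is normalized by $\Alt(X)$ and is not transitive, hence $J\subset K_0$.
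We now follow the sequence defining $K$. Assume that $J$ lies in a term $H$.

Suppose that the next term is $H\cap L(R)$.
For $z$ at distance at least $4$ from $\omega$, we have $\beta_\omega(z,\sigma)=1$,
so that $\beta_\omega(z,J)\subset R$.
As $J$ is normal and $\Gamma$ is transitive, this holds for all $z$. Thus $J\subset L(R)$.

Suppose that the next term is $H^{\sharp m}$, and fix $x\in X$.
Modulo $m$ we have $\cro_H(\gamma)=\cro_H(\sigma)$.
By Lemma \ref{basic}(ii), this vector involves only hyperplanes
all of whose edges $(w,v')$ have $xw$ at distance less than $4$ from $x$;
this condition is $H$-invariant.
By transitivity, every hyperplane has a $\Gamma$-translate which violates it.
As $J$ is normal, all coordinates of $\cro_H(\gamma)$ vanish modulo $m$.
\end{proof}

\subsection{End of the proof}
Choose $K$ as in Lemma \ref{notorsion}.
If some admissible subgroup does not contain $g$, choose it so that $g\notin K$.
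Otherwise $g\in(K^{\sharp m})^{\sharp m'}$ for all $m,m'$.
Finitely many distinct points of $K^\sharp\backslash\K$ remain distinct modulo a suitable $K^{\sharp m}$,
so that $g\in(K^\sharp)^\sharp$ in this case.

Let $C$ and $M$ be the images of $\Gamma$ and $\Gamma\cap K$ in $\Lambda/K^\sharp$.
Crossing numbers define
$$
\psi : F\longrightarrow\Z^{(K^\sharp\backslash\K)}\rtimes C,
$$
with image $G=\Gamma/(\Gamma\cap(K^\sharp)^\sharp)$.
Condition (L1) holds for the image of $\tilde\kappa$, by Lemma \ref{faithful}.
For (L2), choose a connected infinite cyclic covering of $Z$.
By Lemma \ref{basic}(iii), the translation of one fibre is a non-zero homomorphism $M\to\Z$.
By Lemma \ref{basic}(ii), it vanishes on the stabilizer of every point of $K^\sharp\backslash\K$.

If $g$ is non-trivial in $P$, it is not in $N$, and it normally generates $[G,G]$ by Lemma \ref{maximal}.
Enlarge $\Rel$ by finitely many relations of $G$ which express this.
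If $g$ is trivial in $G$, add $g$ to $\Rel$.
Apply Lemma \ref{realize}, taking for $M'$ the image of $\Gamma\cap K^{\sharp m}$ for a suitable $m$.
Then (a) and (b) hold, and (Fai) follows from Lemma \ref{faithful} for $K^{\sharp m}$.

Let $V'$ be the new set of colours.
Summation over $K$-orbits maps the image of $F$ in $\Z^{V'}\rtimes P'$ onto the torsion-free group $C$.
The kernel of this map is trivial in $P'$, hence lies in $\Z^{V'}$. This proves (TF).
\hfill$\square$

\section{\textbf{Proof of Proposition \ref{growth}}}
\label{sectiongrowth}

\subsection{Mirrors}
In this subsection the model is arbitrary.
A \textbf{tile} is a finite network without special edges,
with two distinguished pendant edges, its entrance and its exit.
On each of them, the \textbf{port} is the sheet of the second small edge.
Tiles are put in series by identifying the end vertex of an exit with that of the next entrance;
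the resulting vertices are the \textbf{joints}.

Let $w=w_1\cdots w_n$ be a word in the letters of $W$.
A \textbf{traverse} of a tile $T$ is a triple $(i,j,z)$, with $0\le i<j\le n$ and $z$ in the entrance port,
such that $zw_{i+1}\cdots w_j$ is in the exit port
and no intermediate position is in either port.
Let $\nu(T,w)$ be the number of traverses.
It depends only on the part of $T$ between the ports, and $\nu(T,w)\le|P|n$.
Traverses in the opposite direction are counted by $\nu(T,w^{-1})$.

\begin{lem}
\label{mirrors}
There are tiles $T_k$, with $O(6^k)$ edges,
such that $\nu(T_k,w)\le(2/3)^k|P|n$ for every word $w$ of length $n$.
\end{lem}

\begin{proof}
Let $T_0$ be a path of length $2$.
Given $T=T_k$, attach two loops at the end vertex of the exit, to obtain a network $T^+$.
A closed path in $T^+$ has a class $\lambda\in(\Z/2)^2$, which counts its passages through the two loops.
Each of the three non-zero homomorphisms $\chi : (\Z/2)^2\to\Z/2$
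defines a connected double covering $T^\chi$ of $T^+$.
It is a tile, whose entrance and exit are the two lifts of the entrance of $T$.

A traverse of $T^\chi$ projects to an excursion in $X(T^+)$ from the entrance port back to it,
whose class satisfies $\chi(\lambda)=1$.
For a given excursion, this holds for at most two of the three $\chi$.
An excursion with $\lambda\ne0$ begins with a traverse of $T$, and is determined by it. Hence
$$
\sum_\chi\nu(T^\chi,w)\le2\,\nu(T,w).
$$
Let $T_{k+1}$ consist of the three tiles $T^\chi$ in series.
A traverse of $T_{k+1}$ contains a traverse of each $T^\chi$,
and is determined by it, since letters act as permutations.
Thus $\nu(T_{k+1},w)\le\min_\chi\nu(T^\chi,w)\le\frac23\nu(T_k,w)$.
If $T_k$ has $d$ edges, then $T_{k+1}$ has $6d+12$.
\end{proof}

From now on we set $n=9^k$, and implied constants do not depend on $k$.

\begin{obs}
\label{visitors}
Consider a line or a long cycle of copies of $T_k$, with $k\ge1$,
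possibly with a network of bounded size attached at one joint.
Let $U$ be the set of particles within distance $2$ of some joint,
together with the attached network if it is at this joint.
\emph{Under a word of length $O(n)$, only $O(6^k)$ particles visit $U$.}

Indeed, $O(6^k)$ particles start in $U$ or in the four nearest tiles.
Any other visitor traverses one of the two outer ones,
and distinct particles give distinct traverses.
\end{obs}

\subsection{Small entropy, with torsion allowed}

\begin{lem}
\label{small}
Given a model and $\varepsilon>0$, there are a model $\theta' : F\to W'=A'\rtimes P'$
and a homomorphism $\pi : W\to W'$, with $\theta'=\pi\theta$ and $\pi(P)\subset P'$, such that
\begin{enumerate}
\item[(i)] the group $S=\theta'(F)$ has entropy less than $\varepsilon$;
\item[(ii)] for some clique $\kappa^+$, we have $\pi(A_{\st v})\subset A'_{\kappa^+}P'$ for all $v\in V$.
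\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the generators of $\Gamma$ are words of length at most $h$ in the letters.
Let $Z_0$ be a cycle of $3(hn+10)$ copies of $T_k$, and let $\sigma$ be its rotation by a third of a turn.
Choose a joint $j$ and a free sheet $\omega$ on it.
Let $Z$ be obtained by attaching a flower to $\sigma^2j$ by a special edge, and set $Y=X(Z)$.
Then $X(Z_0)\subset Y$ and $\log|Y|=O(k)$.

Let $P'$ be the image of $W$ in $P\times\Sy(Y)$.
The image of $A$ lies in $\Alt(Y)$, since the $a_v$ have only cycles of odd length.
By Lemma \ref{alt}, the normal closure of $c_1$ in $\Gamma$ maps onto $\{1\}\times\Alt(Y)$.
Hence $\Gamma$ maps onto $P'$.

\emph{The model.}
The new colours are the pairs $(v,\tau)$, where $v\in V_*$ and $\tau$ is a transposition of $Y$.
The group $P'$ acts on $v$ through $P$, and on $\tau$ by conjugation.
Two distinct colours are adjacent when their transpositions commute.
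Given two transpositions, there is a third one which commutes with neither,
so that two stars never cover the set of colours.

Let $Y_0$ be the set of particles within distance $hn+5$ of $\omega$.
For $y\in Y_0$, let $\tau_y$ be the transposition $(y,\sigma y)$.
These transpositions commute, so that the pairs $(v,\tau_y)$ form a clique $\kappa^+$.
As long as the path of $y$ under a word $w^{-1}$ stays in $Y_0$, we have
\begin{equation}
\tag{Par}
\label{Par}
w\,\tau_y\,w^{-1}=\tau_{yw^{-1}} .
\end{equation}
Set $O_v=\omega A_{\st v}$. This set is within distance $2$ of $\omega$,
it is invariant under $A_{\st v}$, and $O_{pv}=O_vp^{-1}$.
Denoting by a bar images in $P'$, define $\pi(p)=\bar p$, and
$$
\pi(a_v)=\Big(\prod_{y\in O_v}a_{(v,\tau_y)}\Big)\bar a_v\quad\text{for } v\in V_*,
\qquad \pi(a_v)=1\quad\text{for } v\notin V_* .
$$
For $v'\in\st v$, the element $\bar a_{v'}$ permutes the factors of this product, by (\ref{Par}).
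It follows that $\pi$ respects the relations of $W$.
Claim (ii) follows from (\ref{Par}) and Lemma \ref{basic}(ii).

Set $\kappa'=\{(v,\tau_y) : v\in\kappa,\ y\in O_v\}$.
Then $\theta'(s_i)\in P'$ and $\theta'(c)=a_{\kappa'}\bar c$, and $\bar c$ preserves $\kappa'$.
Since $P'$ contains $\Alt(Y)$, the translates of $\kappa'$ cover all colours.
This gives (Gen) and (Irr).
The kernel of the action of $P'$ on these translates is trivial in $P$, by (Fai) for the given model.
It is then a subgroup of $\Sy(Y)$ which is normalized by $\Alt(Y)$ and does not contain it.
Hence it is trivial, and (Fai) holds.

\emph{The count.}
Consider a word $w$ of length at most $hn$.
Its action on $X(Z_0)$ commutes with the rotations, and so is determined by the images of $O(6^k)$ particles.
Its action on $Y$ is the same, except for the particles which visit $\sigma^2j$ or the attached network.
By Observation \ref{visitors}, there are $O(6^k)$ of these.
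This leaves $\exp(O(k6^k))$ possibilities for $\bar w$.

By (\ref{Par}), the $A'$-coordinate of $\pi(w)$ is a product of commuting generators $a_{(v,\tau_y)}$,
with exponents at most $hn$ in absolute value, where $y$ visits $\bigcup_vO_v$.
There are again $O(6^k)$ such particles, hence $\exp(O(k6^k))$ possibilities.
The entropy of $S$ is therefore $O(k(2/3)^k)$, and it remains to take $k$ large.
\end{proof}

\subsection{Removing the torsion}
The group $S$ may have torsion, but only through the finite group $P'$.
Finitely many crossing numbers of the original model suffice to lift this torsion.
We spread them along a second chain of mirrors, chosen afterwards,
so that they contribute almost nothing to the entropy.

Fix a torsion-free model satisfying $\Rel$, and apply Lemma \ref{small} with $\varepsilon/2$.
Primes now refer to the model obtained in this way.
Choose a stable subgroup $R$ of $A$ with $\pi(R)\subset A'$.
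By (TF) and Lemma \ref{stable}(ii), the image of $\Gamma$ in $W/R^\sharp$ is torsion-free.
These data are fixed, and we use a new parameter $k$, again with $n=9^k$.

\emph{The lamp system.}
Take the tile $T_k$ of Lemma \ref{mirrors} \emph{for the model $\theta'$}.
Let $Z$ be obtained by identifying its two end vertices,
and let $\tilde Z$ be the line of copies of $T_k$ which covers $Z$.
Set $\Omega=X(\tilde Z)$. The group $W$ acts on $\Omega$ through $\pi$.
Choose a stable subgroup $R'$ of $A'$ which acts trivially on $X(Z)$.
By Lemma \ref{basic}(iii), $R'^\sharp$ acts trivially on $\Omega$.

Let $\omega\subset\Omega$ be a free sheet at a joint, and set $O_v=\omega\,\pi(A_{\st v})$ for $v\in V$.
By Lemmas \ref{small}(ii) and \ref{basic}(ii), this set is within distance $2$ of $\omega$.
As before, it is invariant under $A_{\st v}$, and $O_{pv}=O_vp^{-1}$.

Let $C$ be the image of $F$ in $W/R\times W'/R'^\sharp$,
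and let $M$ be its intersection with $\{1\}\times R'/R'^\sharp$. Set
$$
\W=\big((R\backslash\K)\times\Omega\big)\ \sqcup\ \big(R'^\sharp\backslash\K'\big),
$$
where $C$ acts on $\Omega$ on the left by $g\cdot y=yg^{-1}$.
To an edge $(w,v)$ of $\Xi$, assign the sum of the points $(RH,yw^{-1})$,
where $H$ is a wall containing this edge and $y\in O_v$.
This assignment is equivariant, and gives the same value to opposite edges of a square.
Summation along paths defines a cocycle $f_1$ with values in functions on the first part of $\W$.
Crossing numbers in $\Xi'$ define a cocycle $f_2$ for the second part.
Together they give a homomorphism $\psi : F\to\Z^{(\W)}\rtimes C$.
Its image $G$ is a quotient of $\Gamma$.

Condition (L1) holds for the union $\kappa''$ of the image of $\tilde\kappa'$
and of the set of pairs $(RH,y)$, where $H$ is the bundle of $(1,v)$, with $v\in\kappa$ and $y\in O_v$.

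For (L2), let $\W_0$ be the orbit of a point of the image of $\tilde\kappa'$.
For $y\in\Omega$, the translation of the fibre through $y$
is a non-zero homomorphism $\varphi_y : M\to\Z$, by Lemma \ref{basic}(iii).
It vanishes on the stabilizer of every point of $R'^\sharp\backslash\K'$, by Lemma \ref{basic}(ii).
It also vanishes on the stabilizer of every point $(RH,y)$.
This proves (L2).

\emph{The count.}
The image of a word in $G$ is determined by its images in $S$ and in $W/R$, together with $f_1$.
For a word of length at most $n$, the support of $f_1$ involves only particles which visit $\bigcup_vO_v$.
By Observation \ref{visitors}, there are $O(6^k)$ of them,
and they are among the $O(6^kn)$ particles at distance $O(n)$ from $\omega$.
The values of $f_1$ are $O(n)$, and the finite set $R\backslash\K$ does not depend on $k$. Hence
$$
|B_G(n)|\le|B_S(n)|\,\exp(O(k6^k))\le\exp(\varepsilon n)
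$$
for $k$ large. Fix such a $k$.

\emph{The model.}
Apply Lemma \ref{realize} to the union of $\Rel$ and of the relations of $G$ of length at most $2n$.
Take for $M'$ the intersection of $M$ with $\{1\}\times R'^{\sharp m}/R'^\sharp$, for a suitable $m$.
Denote by $V''$ and $P''$ the resulting set of colours and finite group.
Only (Fai) and (TF) remain to be checked.

An element of $F$ which preserves all translates of $\kappa''$ modulo $M'$
preserves all translates of $\tilde\kappa$ modulo $R$, and of $\tilde\kappa'$ modulo $R'^{\sharp m}$.
By Lemma \ref{stable}(i) and (iii), it maps into $R$ and into $R'^{\sharp m}$,
so that it is trivial in $P''$.

Suppose finally that $g\in F$ has finite order in $\Z^{V''}\rtimes P''$.
Summing $f_1$ over $\Omega$ gives the crossing numbers modulo $R$, up to the non-zero factors $|O_v|$.
Thus $\theta(g)$ has finite order in $W/R^\sharp$, and so lies in $R^\sharp$.
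In particular $\theta'(g)\in A'$.
Summing $f_2$ over $R'$-orbits shows that $\theta'(g)$ has finite order in $A'/R'^\sharp$.
By Lemma \ref{stable}(ii), it lies in $R'^\sharp$.
Hence $g$ is trivial in $C$, and its image in $\Z^{V''}\rtimes P''$
is an element of finite order of $\Z^{V''}$, that is, the identity.
\hfill$\square$

\appendix

\section{\textbf{Three lemmas on cycles and wreath products}}
\label{AppA}

The first lemma is classical; compare with \cite[Appendix A]{BaHa18}.

\begin{lem}
\label{cycles}
\begin{enumerate}
\item[(i)] If the supports of two cycles share exactly one point,
their commutator is a $3$-cycle, which moves this point and one other point of each support.
\item[(ii)] A family of $3$-cycles whose supports form a connected hypergraph
on a finite set $X$ generates $\Alt(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (i) is a direct computation.
Claim (ii) follows by induction: for $|U|\ge3$, the group $\Alt(U)$
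and a $3$-cycle whose support $U'$ meets $U$ generate $\Alt(U\cup U')$.
\end{proof}

The second lemma is a form of Higman's theorem \cite{Higm55},
according to which the quotient of a free group by the commutator subgroup
of a normal subgroup is torsion-free.

\begin{lem}
\label{cycleproduct}
Let $b$ be an automorphism of prime order $e$ of an oriented graph, without fixed vertex.
Let $\gamma$ be the integral $1$-chain of a path from a vertex $t$ to $bt$.
Then $\gamma+b\gamma+\dots+b^{e-1}\gamma\ne0$.
In other words, $(\gamma,b)$ has infinite order in the wreath product of $\Z$
by the symmetric group of the edges.
\end{lem}

\begin{proof}
The coefficients of this sum are the cycle products of $(\gamma,b)$,
namely the sums of $\gamma$ over the cycles of $b$.
If they all vanish, then $\gamma=b\delta-\delta$ for some integral chain $\delta$,
and the $0$-chain $\partial\delta-t$ is invariant under $b$.
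The sum of its coefficients is then a multiple of $e$. But this sum is $-1$.
\end{proof}

\begin{lem}
\label{overgroup}
A torsion-free subgroup $E$ of $\Z^V\rtimes P$ is contained in a torsion-free subgroup of finite index.
\end{lem}

\begin{proof}
Let $w\in E$ project to an element $p\in P$ of prime order $e$.
Set $N_p=(1+p+\dots+p^{e-1})(E\cap\Z^V)$.
As $E$ is torsion-free, $w^e\notin N_p$.
Choose $m$ such that $w^e\notin N_p+m\Z^V$, for each of the finitely many $p$.
The elements of $E\cdot m\Z^V$ above $p$ have their $e$th powers in $w^e+N_p+m\Z^V$.
Hence $E\cdot m\Z^V$ has no element of prime order.
\end{proof}

\section{\textbf{Reminder on cohomology}}
\label{AppB}

Coefficients are in $\mathbf F_e$, with $e$ prime.
Right-angled Artin groups are good in the sense of Serre \cite[Theorem 3.15]{Lore08},
and so are their subgroups of finite index \cite[Section 2]{Schr14}.
As these groups have finite classifying spaces, it follows that:
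\begin{itemize}
\item[(Good)]
a subgroup $B$ of finite index in a right-angled Artin group has a subgroup $B'$ of finite index
such that $H^n(B)\to H^n(B')$ is zero for all $n\ge1$.
\end{itemize}
For a group $K$ acting on a tree without inversions, there is an exact sequence
\begin{equation}
\tag{MV}
\prod_{\text{edges } y}H^{n-1}(K_y)\longrightarrow H^n(K)\longrightarrow\prod_{\text{vertices } t}H^n(K_t),
\end{equation}
with products over representatives of the orbits \cite[Chapter VII]{Brow82}.
It is natural under restriction to subgroups.

The last lemma is a finite version of the fact that a good group of finite cohomological dimension
has a torsion-free profinite completion; see \cite{Schr14}.

\begin{lem}
\label{smith}
Let $\Lambda$ act freely on a contractible complex of dimension $d$.
Let $K_0\supset K_1\supset\dots\supset K_d$ be normal subgroups
such that $H^n(K_i)\to H^n(K_{i+1})$ is zero for all $n\ge1$ and $i<d$.
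If $w\in\Lambda$ and $w^e\in K_d$, then $w\in K_0$.
\end{lem}

\begin{proof}
Otherwise, each $\langle w\rangle K_i$ is an extension of $\Z/e$ by $K_i$.
Let $E(i)$ be its Lyndon--Hochschild--Serre spectral sequence.
The map $E(i)\to E(i+1)$ is the identity on the bottom row of $E_2$.
It is zero on the other rows of $E_2$, hence on the other rows of all later pages.

Let $\xi\ne0$ be in $H^{d+1}(\Z/e)$.
Since $H^{d+1}(\langle w\rangle K_0)=0$, the class $\xi$ vanishes in $E_{d+2}(0)$.
If $\xi$ vanishes in $E_{s+1}(i)$, with $s\ge2$,
it is the image under $d_s$ of an element of row $s-1$, and therefore vanishes in $E_s(i+1)$.
After $d$ steps, $\xi$ vanishes in $E_2(d)$, a contradiction.
\end{proof}

\end{document}
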